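\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
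\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Tame families and integral Main Conjectures]{Tame families and integral Iwasawa Main Conjectures for ${\rm GL}_2$ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve over a totally real field $F$ of degree $d$, and $p>3$ a good ordinary prime with $E[p]$ irreducible. Assume that the discriminant of $F$ is prime to $p$ and to the conductor of $E$. We prove that the characteristic ideal of the cyclotomic Selmer group divides the $p$-adic $L$-function integrally, with quotient a power of $p$. If $E[p]$ has no vexing primes, and $d$ is even or a ramification hypothesis holds, we prove the exact equality, including $\mu$-invariants.

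We also prove the equality in the $(d+1)$-variable Main Conjecture over $FK$, for $K$ imaginary quadratic, with no splitting condition on $K$. It holds after inverting $p$, and integrally in the cases above and for $F=\Q$. In particular, we obtain the two-variable Main Conjecture at inert primes.

The upper bounds are deduced from Wan's lower bound over auxiliary tame extensions, by showing that the algebraic $p$-adic $L$-function becomes irreducible once enough tame variables are added.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a modular elliptic curve of conductor $\fn$ over a totally real field $F$ of degree $d$, and let $p>3$ be a prime such that $E$ has good ordinary reduction at all primes above $p$. This paper concerns the Iwasawa Main Conjectures for $E$ over the cyclotomic $\Z_p$-extension of $F$ and over the $\Z_p^{d+1}$-extension of a CM field $FK$, with emphasis on the exact power of $p$ (see Theorems~\ref{thm:cyc} and~\ref{thm:CM}).

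Write $D_L$ and $G_L$ for the discriminant and the absolute Galois group of a number field $L$. We assume throughout that
\begin{equation}\label{ur}\tag{ur}
(D_F,\,p\,\Nm\fn)=1
\end{equation}
and
\begin{equation}\label{irr}\tag{irr$_F$}
\text{$G_F$ acts irreducibly on $E[p]$.}
\end{equation}

\subsection{Cyclotomic Main Conjecture}

Let $F_\infty/F$ be the cyclotomic $\Z_p$-extension, with Iwasawa algebra $\Lambda_F$, and let $\X(E/F_\infty)$ be the Pontryagin dual of ${\rm Sel}_{p^\infty}(E/F_\infty)$. Let $\CL_p(E/F)\in\Lambda_F$ be the $p$-adic $L$-function of $E$, normalized by the period $\Omega_E^+$ coming from the integral cohomology of the Hilbert modular variety (see \S\ref{ss:setting}). With this period, Mazur's conjecture \cite{Maz} takes the following form.

\begin{conj}\label{conj:cyc}
The $\Lambda_F$-module $\X(E/F_\infty)$ is torsion, and $\CL_p(E/F)$ generates its characteristic ideal.
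\end{conj}

For $F=\Q$, Kato \cite{Kato} proved the upper bound for the Selmer group and Skinner--Urban \cite{SU} the lower bound, under hypotheses on the image and the ramification of $E[p]$. Burungale--Castella--Skinner \cite{BCS} removed the ramification hypothesis by base change, and Yan--Zhu \cite{YZ} included $p=3$. The hypothesis on the image has recently been removed by Fan--Wan \cite{FW} and Xu \cite[Thm.~C]{Xu}. For reducible $E[p]$ see \cite{CGS,KY}.

Kato's Euler system is not available for $F\neq\Q$. Wan \cite{Wan} proved a lower bound over CM extensions of $F$, which on the cyclotomic line involves $E$ together with a quadratic twist. For real quadratic $F$, Loeffler--Zerbes \cite{LZ} obtained the upper bound, and then the Main Conjecture, under technical hypotheses, using an Euler system for ${\rm GSp}_4$.

To state our result, let $\mathcal V$ be the set of vexing primes for $E[p]$. These are the primes $v$ of $F$ with $\Nm v\equiv-1\pmod p$ such that $E[p]\otimes\overline{\mathbb F}_p$ is irreducible for the decomposition group at $v$ and reducible for the inertia group. Consider also the condition
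\begin{equation}\label{mult}\tag{mult}
\parbox{0.78\textwidth}{for some rational prime $\ell$, the bad primes of $E$ above $\ell$ of odd residue degree are odd in number, and each is a multiplicative prime at which $E[p]$ is ramified.}
\end{equation}
The characteristic ideal of a non-torsion module is taken to be zero.

\begin{thm}\label{thm:cyc}
Let $(E,F,p)$ be as above.
\begin{itemize}
\item[(a)] There is an integer $e\geq0$ such that
\[
\bigl(\CL_p(E/F)\bigr)=p^e\cdot\ch_{\Lambda_F}\bigl(\X(E/F_\infty)\bigr)
\]
in $\Lambda_F$. In particular, $\X(E/F_\infty)$ is torsion if and only if $\CL_p(E/F)\neq0$.
\item[(b)] Suppose that $d\geq2$, that $\mathcal V=\emptyset$, and that $d$ is even or \eqref{mult} holds. Then one can take $e=0$. Hence Conjecture~\ref{conj:cyc} holds as soon as $\CL_p(E/F)\neq0$.
\end{itemize}
\end{thm}

\begin{rem}\hfill
\begin{enumerate}
\item[(i)] We do not assume that $E[p]$ has large image, that $p$ is non-anomalous or prime to the Tamagawa numbers, or that any cyclotomic $\mu$-invariant vanishes. The set $\mathcal V$ is empty if $E$ is semistable, and for a given $E$ it is empty for almost all $p$.
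\item[(ii)] Two things separate the theorem from Conjecture~\ref{conj:cyc} under \eqref{ur} and \eqref{irr}. We do not prove that $\CL_p(E/F)\neq0$, which holds for instance when $L(E,1)\neq0$. Nor do we prove that $e=0$ outside the cases in (b), although this follows from (a) when $p\nmid\CL_p(E/F)$.
\end{enumerate}
\end{rem}

\subsection{Main Conjectures over CM fields}

Let $K$ be an imaginary quadratic field with
\begin{equation}\label{disc}\tag{disc}
(D_K,\,p\,D_F\,\Nm\fn)=1,
\end{equation}
and put $M=FK$. Let $M_\infty$ be the compositum of the cyclotomic $\Z_p$-extension and the anticyclotomic $\Z_p^d$-extension of $M$, with Iwasawa algebra $\Lambda_M$. Let $\CL_p(E/M)$ be the $(d+1)$-variable $p$-adic $L$-function, normalized by $\Omega_E^+\Omega_{E^K}^+$, where $E^K$ is the quadratic twist.

\begin{thm}\label{thm:CM}
Let $K$ satisfy \eqref{disc}.
\begin{itemize}
\item[(a)] We have $\ch_{\Lambda_M}\bigl(\X(E/M_\infty)\bigr)=\bigl(\CL_p(E/M)\bigr)$ in $\Lambda_M\otimes\overline\Q_p$.
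\item[(b)] Under the hypotheses of Theorem~\ref{thm:cyc}(b), the equality holds integrally.
\end{itemize}
\end{thm}

No prime is required to split in $K$, and the root number is arbitrary. The earlier two-variable results of \cite{SU,BCS,YZ} require $p$ to split. For general $F$, a conditional result is in \cite{VO}. Combining part (a) with the known case $F=\Q$ of Mazur's conjecture, we obtain the following.

\begin{cor}\label{cor:2var}
Let $E/\Q$ be an elliptic curve of conductor $N$, let $p>3$ be a good ordinary prime with $E[p]$ irreducible, and let $K$ be any imaginary quadratic field with $(D_K,Np)=1$. Then $\X(E/K_\infty)$ is $\Lambda_K$-torsion, and its characteristic ideal is generated by the two-variable $p$-adic $L$-function, normalized by the real N\'eron periods of $E$ and $E^K$.
\end{cor}

\subsection{An application}

\begin{cor}\label{cor:BSD}
Under the hypotheses of Theorem~\ref{thm:cyc}(b), if $L(E,1)\neq0$ then
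\[
\ord_p\biggl(\frac{L(E,1)}{\Omega_E^+}\biggr)=\ord_p\Bigl(\#{\rm Sel}_{p^\infty}(E/F)\cdot\prod_{v\nmid\infty}c_v(E)\Bigr).
\]
\end{cor}

\begin{proof}
Evaluate both sides of Theorem~\ref{thm:cyc}(b) at the trivial character, using the interpolation formula \eqref{eq:interp}, Mazur's control theorem and the Euler characteristic formula \cite[Thm.~4.1]{Gr}.
\end{proof}

\subsection{About the proofs}

We construct no Euler system. As in \cite{BCS}, we start from Wan's divisibility over a suitable CM field $M/F$, but we apply it over $MF'$ for all $F'$ in a large supply of tamely ramified cyclic $p$-extensions of $F$. Patching these fields gives power series $\CL^\Phi$ and $\CD^\Phi$ over $\Lambda_M$ in finitely many new variables. They deform the analytic and the algebraic $p$-adic $L$-functions.

The main algebraic point is that $\CD^\Phi$ is \emph{irreducible} once there are enough variables (\S\ref{sec:fam}). Wan's theorem says that each zero of $\CL^\Phi$ at a tame character $\chi$ is a zero of $\CD^\Phi$ at some power of $\chi$. An Euler factor at one auxiliary prime forces $\CL^\Phi$ to have zeros, and determines this power up to sign. A theorem of Monsky then gives a common factor of the two series, and irreducibility gives the upper bound (\S\ref{sec:opp}). This argument needs to know that $\X(E/M_\infty)$ is torsion, which we take from Cornut--Vatsal and Nekov\'a\v r.

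The power of $p$ is controlled because $p\nmid\CD^\Phi$, even on the cyclotomic line. The upper bound therefore holds for any period that makes the modular symbols integral. To match it with Wan's lower bound, only the elementary half of a period comparison is needed. Finally, the series $\CD^\Phi$ of different quadratic twists can be made coprime, and unique factorization separates the factors introduced by base change (\S\ref{sec:bc}).

Several of the tools have earlier sources. Patching is due to Taylor--Wiles \cite{TW}; we use Scholze's ultrafilter version \cite{Sch}, which Sweeting \cite{Sw} applied in Iwasawa theory. Measures in tame directions are studied by Kriz--Nordentoft \cite{KN}, and Kurihara \cite{Kur} draws structural information on Selmer groups from Main Conjectures over auxiliary fields. A commutator argument producing generic Bockstein maps, like the one in Proposition~\ref{prop:versal}, appears in \cite[\S4]{Xu}, where it is attributed to a manuscript of OpenAI and to \cite{FW}. There it is used at the prime $(p)$ of the cyclotomic Iwasawa algebra, in the presence of an Euler system.

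\section{Main Conjecture over CM fields}

\subsection{Setting}\label{ss:setting}

Fix an isomorphism $\overline\Q_p\simeq\mathbb C$. Constants in $\overline\Z_p^\times$ are ignored, and $a\sim b$ means that $a$ and $b$ differ by a unit of the integral ring at hand. Let $\rho$ be the representation of $G_F$ on the Tate module $T$, and $\bar\rho$ its reduction, which is absolutely irreducible because it is odd. For a prime $w$ write $G_w$, $I_w$ and $\Fr_w$ for a decomposition group, its inertia subgroup and an arithmetic Frobenius. For $w\mid p$ we have $0\to T_w^+\to T\to T_w^-\to0$, where $T_w^-$ is unramified and $\Fr_w$ acts on it by the unit root $\alpha_w$, which is not a root of unity.

\begin{lemma}\label{lem:image}
Let $L/F$ be a finite extension unramified at $p$ with $\bar\rho|_{G_L}$ absolutely irreducible. Then $\bar\rho$ is absolutely irreducible over every abelian $p$-extension of $L(\mu_p)$, and some $\sigma_0\in G_L$ generating a pro-$2$ group has $\rho(\sigma_0)=-1$.
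\end{lemma}

\begin{proof}
If $\bar\rho$ becomes reducible in a cyclic extension, it is induced from the quadratic subextension. This excludes $p$-extensions. For $L(\mu_p)/L$ it would give $\{1,\omega\}=\{\omega^{(p-1)/2},\omega^{(p+1)/2}\}$ on inertia at $p$, with $\omega$ the mod $p$ cyclotomic character, which is impossible for $p>3$. An absolutely irreducible subgroup of ${\rm SL}_2(\Fp)$ has even order, so it contains $-1$. Take for $\sigma_0$ the $2$-part of a lift.
\end{proof}

In the rest of \S\ref{ss:setting}, $L$ is a totally real or CM solvable extension of $F$ as in the lemma. If $L$ is totally real, $\Gamma_L$ is its cyclotomic Galois group. If $L$ is CM, then $\Gamma_L=\Gamma_L^+\times\Gamma_L^-$ is the product of the cyclotomic and anticyclotomic groups. Put $\Lambda_L=\Z_p\ps{\Gamma_L}$.

\subsubsection*{Selmer complexes}
Let $R$ be a complete noetherian local ring with finite residue field of characteristic $p$. Let $\Psi:G_L\to1+\fm_R$ be a finitely ramified character, unramified at the bad primes, and put $W=T\otimes R(\Psi)$. Let $G$ be the Galois group of the maximal extension of $L$ unramified outside a large finite set of places. At the finite primes $w$ of this set we impose local conditions $U_w\to C(G_w,W)$, where $C$ denotes continuous cochains. For $w\mid p$ take $U_w=C(G_w,T_w^+\otimes R(\Psi))$. For $w\nmid p$ take the unramified condition $C(G_w/I_w,T^{I_w}\otimes R(\Psi))$, except at a specified set of \emph{relaxed} primes, containing those where $\Psi$ ramifies, at which $U_w=C(G_w,W)$. The Selmer complex \cite{Nek1} is
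\[
\Cone\Bigl(C(G,W)\oplus\bigoplus_wU_w\to\bigoplus_wC(G_w,W)\Bigr)[-1].
\]
It is perfect, commutes with derived base change, and has Euler characteristic zero. By irreducibility, its reduction modulo $\fm_R$ has cohomology only in degrees $1$ and $2$. It thus has a minimal representative
\begin{equation}\label{eq:square}
R^s\xrightarrow{\ \sD\ }R^s\qquad\text{in degrees $1$ and $2$.}
\end{equation}
For a finite $R$-module $N$, the map $\sD$ on $N^s$ computes the cohomology $\tH^i(W\otimes N)$ of the Selmer complex of $W\otimes N$, whose local conditions we denote $U_w(N)$.

For $R=\Lambda_L$, the tautological $\Psi$ and no relaxed primes, put $\CD(E/L)=\det\sD$. Then
\begin{equation}\label{eq:ch}
\bigl(\CD(E/L)\bigr)=\ch_{\Lambda_L}\bigl(\X(E/L_\infty)\bigr).
\end{equation}
Indeed, $\rH^1(G_w,W)$ is unramified for $w\nmid p$. So by Poitou--Tate duality and \cite{CG}, the module $\X(E/L_\infty)$ is the kernel of a map from $\tH^2(W)$ to the pseudo-null module $\bigoplus_{w\mid p}\rH^2(U_w)$. Both sides of the Main Conjecture satisfy a functional equation, so conventions differing by the inversion of $\Gamma_L$ give the same statements.

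\subsubsection*{$p$-adic $L$-functions}
For a finite set $Q$ of primes of $L$ not dividing $p\fn D_L$, let $G^{\rm ab}_Q$ be the Galois group of the maximal abelian pro-$p$ extension of $L$ unramified outside $Q$ and $p$. There are a period $\Omega\in\mathbb C^\times$, \emph{independent of $Q$}, and elements $\Theta_Q(E/L)\in\Omega\cdot\Z_p\ps{G_Q^{\rm ab}}$ such that
\begin{equation}\label{eq:interp}
\chi\bigl(\Theta_Q(E/L)\bigr)=L^{(p)}(E/L,\chi,1)\cdot\prod_{w\mid p}\gamma(1,\mu_w\chi_w)^{-1}\cdot\prod_{w\in Q}e_w(\chi)
\end{equation}
for all $\chi$ of finite order. Here $L^{(p)}$ omits the Euler factors above $p$, the character $\mu_w$ is unramified with value $\alpha_w$ on uniformizers, and
\[
e_w(\chi)=\begin{cases}\varepsilon(1,\chi_w)^{-1}&\text{if $\chi_w$ is ramified,}\\ a_w(E)-\chi(\Fr_w)-\chi(\Fr_w)^{-1}&\text{otherwise.}\end{cases}
\]
The factors $\gamma$ and $\varepsilon$ are Tate's, for the standard additive character. Let $\Theta(E/L)$ be the projection of $\Theta_\emptyset(E/L)$ to $\Omega\Lambda_L$.

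This is the modular symbol construction (see \cite{MT} over $\Q$, and \cite{Har,Hida,BW} in general). We recall why $\Omega$ does not depend on $Q$. Let $f$ be the ordinary $p$-stabilization of the newform of $E/L$, let $\mathcal Y$ be the locally symmetric space of ${\rm PGL}_2/L$ of level $\Gamma_0(\fn p)$, and let $r$ be the number of infinite places. The form $f$ gives a class in $\rH^r_c(\mathcal Y,\mathbb C)$ with sign $+$ at all real places, which spans its Hecke eigenspace. Write it as $\Omega\delta$ with $\delta$ in the image of $\rH_c^r(\mathcal Y,\Z_p)$. For $\mathfrak f=p^n\prod_{w\in Q}w$, each narrow ray class modulo $\mathfrak f$ gives a Borel--Moore cycle on the \emph{same} space $\mathcal Y$, through
\[
x\mapsto\begin{pmatrix}x&\\&1\end{pmatrix}\prod_{w\mid\mathfrak f}\begin{pmatrix}1&\varpi_w^{-\ord_w\mathfrak f}\\&1\end{pmatrix}.
\]
The integrals of $\delta$ over these cycles, multiplied by $\prod_{w\mid p}\alpha_w^{-n}$, form a $\Z_p$-valued measure. After translation by a group element, \eqref{eq:interp} is the evaluation of the local zeta integrals. For example, if $w\in Q$ and $\chi$ is unramified at $w$, with $x=\chi(\Fr_w)$ and Euler factor $L_w$, the integral is $(\Nm w-1)L_w-\Nm w=xL_w\cdot(a_w(E)-x-x^{-1})$.

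\subsubsection*{Periods}
Take $L=F$. Let $\delta^\pm$ generate the $f$-eigenline in $\rH^d_c(\mathcal Y,\Z_p)/{\rm torsion}$ with all signs equal to $\pm$, and write the corresponding component of the class of $(2\pi i)^df\,dz$ as $\Omega_E^\pm\delta^\pm$. We may take $\Omega=\Omega_E^+$ above, and we put
\[
\CL_p(E/F)=\Theta(E/F)/\Omega_E^+,\qquad\CL_p(E/FK)=\Theta(E/FK)/\Omega_E^+\Omega^+_{E^K}.
\]
Let $\eta$ be a totally odd quadratic character of conductor prime to $p\fn$ and to $Q$. Including this conductor in $\mathfrak f$ shows that
\begin{equation}\label{eq:minus}
\Theta_Q(E^\eta/F)/\Omega_E^-\quad\text{is integral,}
\end{equation}
since the Gauss sum of $\eta$ is a $p$-adic unit.

Let $c_f$ generate the congruence ideal of $f$, so that $c_f$ times the idempotent of $f$ is an integral Hecke operator $t_f$. Hida's canonical period is
\[
\Omega_E^{\rm can}=(2\pi)^{2d}\langle f,f^c|w_{\fn p}\rangle/c_f,
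\]
where $\langle\,,\rangle$ is the Petersson product on $\mathcal Y$ and $w_{\fn p}$ is the Atkin--Lehner involution.

\begin{lemma}\label{lem:period}
The ratio $\Omega_E^+\Omega_E^-/\Omega_E^{\rm can}$ lies in $\overline\Z_p$.
\end{lemma}

\begin{proof}
Localize at the maximal ideal of the Hecke algebra attached to $f$. As $\bar\rho$ is absolutely irreducible, $\rH_c^d(\mathcal Y,\Z_p)$ and $\rH^d(\mathcal Y,\Z_p)$ become equal \cite[Thm.~4.2]{NT}. The isotropy groups of $\mathcal Y$ have order prime to $p$, since $p>3$ is unramified in $F$. Hence the Poincar\'e pairing twisted by $w_{\fn p}$ is a perfect pairing $[\,,]$ modulo torsion, for which Hecke operators are self-adjoint. Choose an integral class $x$ with all signs $-$ and $[\delta^+,x]=1$. Then $t_fx\in\Z_p\delta^-$ and $[\delta^+,t_fx]=c_f$, so $[\delta^+,\delta^-]$ divides $c_f$. On the other hand, $\Omega_E^+\Omega_E^-[\delta^+,\delta^-]\sim c_f\Omega_E^{\rm can}$.
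\end{proof}

\subsection{An Eisenstein congruence divisibility}

Let $M/F$ be a CM quadratic extension.

\begin{hyp}\label{W}\hfill
\begin{itemize}
\item[(W1)] We have $d\geq2$, and $M$ contains an imaginary quadratic field.
\item[(W2)] Every prime of $F$ dividing $pD_F$ splits in $M$. The extension $M/F$ is ramified at some finite prime, and at no prime dividing $\fn$.
\item[(W3)] The bad primes inert in $M$ are multiplicative primes at which $E[p]$ is ramified, and their number has the parity of $d$.
\item[(W4)] $\mathcal V=\emptyset$.
\end{itemize}
\end{hyp}

By (W2), $M$ is linearly disjoint from $F(E[p^\infty])$. In particular $\bar\rho|_{G_M}$ is absolutely irreducible.

\begin{thm}[Wan]\label{thm:wan}
Under Hypothesis~\ref{W}, the element $\Theta(E/M)/\Omega_E^{\rm can}$ divides $\CD(E/M)$ in $\Lambda_M$.
\end{thm}

\begin{proof}
This is the weight two specialization of \cite[Thm.~3]{Wan}, obtained as in \cite[Thm.~3.2.1]{BCS}. The $p$-adic $L$-function there is normalized by the canonical period, and its interpolation formula \cite[Thm.~82]{Wan} agrees with \eqref{eq:interp} up to a unit of $\Lambda_M$. Besides (W2)--(W4) and irreducibility over $M$, that theorem has the following hypotheses (cf.\ \cite[\S3.1]{BCS}). First, $\bar\rho$ must be $p$-distinguished, which holds because $p$ is unramified. Second, it must be absolutely irreducible over $F(\mu_p)$, which is Lemma~\ref{lem:image}; the exceptional case for $p=5$ has $[F(\mu_5):F]=2$ and does not occur. Third, it must have a minimal modular lift. Such a lift exists by the theorem on modular lifts of prescribed local types \cite[Cor.~3.1.7]{Gee}, since $E$ provides an ordinary modular lift.
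\end{proof}

\begin{prop}\label{prop:nonzero}
Under Hypothesis~\ref{W}, both $\CD(E/M)$ and $\Theta(E/M)$ are nonzero.
\end{prop}

\begin{proof}
By (W3) we are in the definite case of \cite[Thm.~1.4]{CV}, which gives a finite order character $\chi$ of $\Gamma_M^-$ with $L(E/M,\chi,1)\neq0$. By \cite[Thm.~A]{Nek2}, such a nonvanishing implies that the Bloch--Kato Selmer group of $T\otimes\Q_p(\chi)$ over $M$ is zero, provided some element of $G_F$ nontrivial on $M$ has eigenvalues $1$ and $\lambda$ on $T$, with $\lambda$ not a root of unity. Inertia at $p$ contains elements with such eigenvalues, and linear disjointness lets us prescribe the action on $M$. As no $\alpha_w$ is a root of unity, this Selmer group equals $\tH^1(T\otimes\chi)\otimes\Q_p$. Thus $\chi(\CD(E/M))\neq0$, and Theorem~\ref{thm:wan} gives $\Theta(E/M)\neq0$.
\end{proof}

\section{Tame families}\label{sec:fam}

\subsection{Definitions}

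Call $H/F$ \emph{admissible} if it is a finite compositum of quadratic extensions, unramified at $p$, with $\bar\rho|_{G_H}$ absolutely irreducible. Fix such an $H$, and $\sigma_0\in G_H$ as in Lemma~\ref{lem:image}. Note that $\sigma_0$ is trivial on $\mu_{p^\infty}$ and in every pro-$p$ quotient of $G_H$. Let $\Sigma_0$ be the set of primes of $F$ dividing $6p\,\Nm\fn\,D_H$.

A prime $\fq\notin\Sigma_0$ of $F$ is \emph{auxiliary} if it has degree one and splits completely in $H$. It is \emph{silent} if moreover $\bar\rho(\Fr_\fq)=-1$. At a silent prime, $E[p]$ has no local cohomology, and $a_\fq(E)-2\equiv-4\pmod p$. Thus relaxing silent primes does not change any Selmer complex, and adding them to $Q$ changes $\Theta_Q$ by a unit.

\begin{lemma}\label{lem:GW}
Let $\Sigma\supset\Sigma_0$ be finite. Any collection of characters $G_v\to\Z/p^n$, $v\in\Sigma$, comes from a character of $G_F$ which outside $\Sigma$ ramifies only at silent primes.
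\end{lemma}

\begin{proof}
By Poitou--Tate duality, it suffices to show that a class $z\in\rH^1(F,\mu_{p^n})$ which is locally trivial at almost all silent primes is zero. Let $H'=H(E[p],\mu_{p^n})$. By Chebotarev, $z$ vanishes on $G_{H'}\sigma_0$, hence on $G_{H'}$. An irreducible subgroup of ${\rm SL}_2(\Fp)$ has order prime to $p$ or is the perfect group ${\rm SL}_2(\Fp)$. So $\Gal(H'/F(\mu_{p^n}))$ has no quotient of order $p$, and $z$ comes from $\rH^1(F(\mu_{p^n})/F,\mu_{p^n})=0$.
\end{proof}

Fix a nonprincipal ultrafilter on the positive integers. Limits in $n$ are taken along it, and ``almost all $n$'' refers to it. An \emph{$H$-family} $\Phi$ consists of a group $\CG\simeq\Z_p^r$, a finite set of marked primes (defined next), and characters
\[
\phi_n:G_F\to\CG/\CG^{p^n}\qquad(n\geq1)
\]
ramified only at silent and marked primes. No compatibility between the $\phi_n$ is required.

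Marked primes are allowed only when $H=M$ satisfies Hypothesis~\ref{W}. A \emph{marked prime} $\fq$ is a sequence of auxiliary primes $\fq_n$, each with a chosen prime of $M$ above it, such that:
\begin{itemize}
\item $\Nm\fq_n\equiv1\pmod{p^n}$, and $t_\fq:=\lim a_{\fq_n}(E)$ satisfies $t_\fq\equiv2\pmod p$ and $t_\fq\neq2$;
\item $\phi_n(I_{\fq_n})$ is generated by the image of a fixed $\sigma_\fq\in\CG\setminus\CG^p$;
\item the chosen Frobenius elements tend to $(\gamma_\fq,g_\fq)\in\Gamma_M\times\CG$ with $1\neq\gamma_\fq\in\Gamma_M^-$.
\end{itemize}
Distinct marked primes are distinct for each $n$. We put
\[
P_t(x)=x^2-tx+1,\qquad P_\fq=P_{t_\fq}(\gamma_\fq g_\fq)\,P_{t_\fq}(\gamma_\fq^{-1}g_\fq).
\]
An \emph{extension} of $\Phi$ is a family with group $\CG\times\CG'$ and characters $(\phi_n,\phi_n')$, whose marked primes include those of $\Phi$, and with $\phi_n'$ unramified at the latter.

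\begin{lemma}\label{lem:mark}
Let $1\neq\gamma\in\Gamma_M^-$. Every $M$-family has an extension with one new marked prime $\fq$, with $\gamma_\fq=\gamma$. If $\pi:\CG\to u^{\Z_p}$ sends $\sigma_{\fq'}$ to a generator for some old marked prime $\fq'$, we can also arrange that $\pi$ sends the $\CG$-component of $g_\fq$ to $u$.
\end{lemma}

\begin{proof}
Lift $\gamma$ to $\tau\in G_M$ generating a pro-$p$ group. Then $\det\rho(\tau)=1$ and ${\rm tr}\,\rho(\tau)\equiv2\pmod p$. The image under $\rho$ of the commutator subgroup of $G_M$ is open in ${\rm SL}_2(\Z_p)$, or, if $E$ has CM, in a norm one torus containing $\rho(\tau)$. Multiplying $\tau$ by an element of the commutator subgroup, we can therefore also arrange ${\rm tr}\,\rho(\tau)\neq2$.

Choose $\fq_n$ with Frobenius $\tau$ in the extension of $M$ cut out by $E[p^n]$, $\Gamma_M/\Gamma_M^{p^n}$ and $\phi_n$. For the last assertion, first multiply $\tau$ by a suitable element of $I_{\fq_n'}$. Lemma~\ref{lem:GW} then gives $\phi_n':G_F\to\Z/p^n$ totally ramified at $\fq_n$ and otherwise ramified only at silent primes.
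\end{proof}

Let $L$ be a totally real or CM field between $F$ and $H$, and put $R_L=\Lambda_L\ps{\CG}$. For each $n$ we have the Selmer complex over $\Lambda_L[\CG/\CG^{p^n}]$, relaxed at the set $Q_n$ of primes of $L$ which are marked or lie above a prime where $\phi_n$ ramifies. The size $s$ in \eqref{eq:square} is bounded independently of $n$, as silent primes do not affect it. By compactness, the matrices have a limit $\sD$ over $R_L$. Put
\[
\CD^\Phi(E/L)=\det\sD\in R_L,\qquad\CL^\Phi(E/L)=\lim_n\bigl(\text{image of }\Theta_{Q_n}(E/L)\bigr)\in\Omega R_L.
\]
The same applies to the twists $E^\eta$ by characters $\eta$ of $\Gal(H/F)$. For $\epsilon=\pm1$, let $x\mapsto x^{[\epsilon]}$ be the $\Lambda_L$-algebra automorphism of $R_L$ given by $g\mapsto g^\epsilon$ on $\CG$. Note that $P_\fq^{[-1]}\sim P_\fq$ and $p\nmid P_\fq$.

\begin{lemma}\label{lem:formal}
The following hold for $\CD$ and for $\CL$.
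\begin{itemize}
\item[(a)] If $\Phi'$ extends $\Phi$, the projection sends $\CD^{\Phi'}(E/M)$ to a unit times $\CD^\Phi(E/M)\prod_\fq P_\fq$, the product being over the new marked primes. For any marked $\fq$ of $\Phi$, the element $\CD^\Phi(E/M)$ is divisible by $P_\fq$ modulo $\sigma_\fq-1$.
\item[(b)] If there are no marked primes, the augmentation $R_L\to\Lambda_L$ sends $\CD^\Phi(E/L)$ and $\CL^\Phi(E/L)$ to unit multiples of $\CD(E/L)$ and $\Theta(E/L)$.
\item[(c)] For $L\subset L'\subset H$, the map $R_{L'}\to R_L$ sends $\CD^\Phi(E/L')$ to a unit times $\prod_\eta\CD^\Phi(E^\eta/L)$, the product being over the characters of $\Gal(L'/L)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ be a prime where $W$ is unramified, with $x=\Psi(\Fr_w)$. Relaxing $w$ multiplies $\det\sD$ by $1-a_w(E)x/\Nm w+x^2/\Nm w$. Adding $w$ to $Q$ multiplies $\Theta_Q$ by $a_w(E)-x-x^{-1}$. At marked primes both factors tend to unit multiples of $P_{t_\fq}(x)$, and at silent primes both are units. This gives (a) and (b). Part (c) follows from Shapiro's lemma for $\CD$. For $\CL$ it follows from \eqref{eq:interp} and the inductivity of local constants, since $L'/L$ is unramified at $p$ and split at $Q_n$.
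\end{proof}

\subsection{Versality}

Fix a family $\Phi$, and let $\Sigma$ consist of $\Sigma_0$ and the marked primes. A character $G_F\to\Z/p^n$ is \emph{split} if it is trivial on $G_v$ for all $v\in\Sigma$ and ramifies only at silent primes. An extension of $\Phi$ by split characters is called a \emph{split extension}.

Let $R$ be $R_L$, or its quotient by $p$ or by $g-1$, for an element $g\in\Gamma_L\times\CG$ that is not a $p$-th power. It is a regular ring. Consider the Selmer complexes over $R$ of finitely many twists $E^\eta$. By Shapiro's lemma, we view them as Selmer complexes over $F$ of free $R$-modules $W_i$, with limit matrices $\sD_i$. In this subsection the local conditions $U_v$ at $v\in\Sigma$ may be arbitrary perfect complexes mapping to the local cochains, provided the Selmer complexes have the form \eqref{eq:square}.

The limits of sequences $(g_n,\phi_n(g_n))$ form a subgroup $\mathbf G\subset G_F\times\CG$, which acts on each $W_i$. Call a prime $\fP$ of $R$ \emph{nondegenerate} if:
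\begin{itemize}
\item[(N1)] over the residue field of $\fP$, the representations $W_i$ and $W_i^*(1)$ of $\mathbf G$ are all absolutely irreducible and pairwise non-isomorphic;
\item[(N2)] there is $c_0\notin\fP$ which, for each finite $R/\fP$-module $N$ and almost all $n$, kills
\[
\rH^0\bigl(\Cone(U_v(N)\to C(G_v,W_i\otimes N))\bigr)\quad\text{and}\quad\rH^2(U_v(N))
\]
for all $i$ and $v\in\Sigma$.
\end{itemize}

A split extension replaces $R$ by $R'=R\ps{Y_1,\dots,Y_r}$, and by minimality we may choose the new matrices $\sD_i'$ to lift the $\sD_i$. We call it \emph{versal} at a prime $\fQ$ of $R'$ if the tuples $(\partial\sD_i'/\partial Y_l)_i$, for $1\leq l\leq r$, span
\[
\bigoplus_i\Hom\bigl(\ker\sD_i'(\fQ),\coker\sD_i'(\fQ)\bigr)
\]
over the residue field of $\fQ$. This says that the linear map $(a_i,b_i,y_l)\mapsto(a_i\sD_i'+\sD_i'b_i+\sum_ly_l\,\partial\sD_i'/\partial Y_l)_i$ onto tuples of matrices is surjective at $\fQ$. Hence it is an open condition.

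\begin{prop}\label{prop:versal}
Some split extension is versal at $\fP+(Y)$ for every nondegenerate prime $\fP$ of $R$.
\end{prop}

\begin{proof}
The set of $\fP$ such that a given extension is versal at $\fP+(Y)$ is open, and it grows with the extension. Since $R$ is noetherian, it suffices to treat one nondegenerate $\fP$. Put $S=R/\fP$, with fraction field $k$.

\emph{Step 1: reduction to finite level.} Choose a $k$-basis $x_{i,1},\dots,x_{i,h_i}$ of $\ker\sD_i(\fP)$ with entries in $S$. Let $c_2\in S$ be the product over $i$ of a nonzero $h_i\times h_i$ minor of these vectors. By (N1) and the density theorem, there is $0\neq c_1\in S$ such that the image of $S[\mathbf G]$ contains
\[
c_1\prod_i\bigl(\End_S(W_i\otimes S)\times\End_S(W_i^*(1)\otimes S)\bigr).
\]
Put $W=\bigoplus_iW_i^{h_i}$, $\sD=\bigoplus_i\sD_i^{\oplus h_i}$, $x=(x_{i,a})$ and $c=c_0^2c_1c_2$.

Fix $m$, and put $S_m=S/\fm_S^m$ and $V=W\otimes S_m$. For almost all $n$, the module $V$ is a $G_F$-module killed by $p^n$, and $x$ defines a class in $\tH^1(V)$. We also write $x$ for its global cocycle. For a split character $\phi$, the cocycle $\phi\cup x$ vanishes on $G_v$ for $v\in\Sigma$. With zero local components it defines
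\[
\beta(\phi)\in\tH^2(V)=\coker(\sD)\otimes S_m.
\]
This is the image of $x$ under the connecting map for the twist of $V[\varepsilon]/(\varepsilon^2)$ by $1+\varepsilon\phi$. So if a sequence of split characters $\phi_n'$ gives the variable $Y$, then $(\partial\sD'/\partial Y)x$ at $Y=0$ reduces to $\beta(\phi_n')$ for almost all $n$. We claim that
\begin{equation}\label{eq:claim}
c\,\tH^2(V)\subset\sum_{\phi\ \rm split}S_m\,\beta(\phi)\qquad\text{for almost all $n$.}
\end{equation}
The set of all $\beta(\phi)$ is a subset of a fixed finite set, so it is the same for almost all $n$. Thus \eqref{eq:claim} for all $m$, together with Krull's intersection theorem, shows that the $S$-span of the vectors $(\partial\sD'/\partial Y)x$, over all sequences, contains $c\cdot\coker(\sD)\otimes S$. Finitely many sequences then give the required extension.

\emph{Step 2: duality.} Let $\lambda:\tH^2(V)\to\Q_p/\Z_p$ kill the right side of \eqref{eq:claim}. We must show that $c\lambda=0$. Choose a finite free $\Z/p^n$-module $\tilde S$ with a surjection $a\mapsto\bar a$ onto $S_m$. Define an extension
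\[
0\to V\to Z\to\tilde S\to0,\qquad g(w,a)=(gw+\bar a\,x(g),a).
\]
Let $Q^0$ be the set of silent primes where $\phi_n$ ramifies. The classes in $\rH^1(F,Z^\vee(1))$ unramified outside $\Sigma\cup Q^0$ form a finite group. So there is a finite set $Q\supset Q^0$ of silent primes such that any of these classes that is locally trivial on $Q$ is locally trivial at every silent prime.

Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma\cup Q$ and infinity. Write $\rH_\Sigma^i$ for the cohomology of $\Cone(C(G,\cdot)\to\bigoplus_{v\in\Sigma}C(G_v,\cdot))[-1]$, and $\rH^i_c$ for the same with $\Sigma\cup Q$ in place of $\Sigma$. Then $\rH^2_c(V)=\rH^2_\Sigma(V)$ maps to $\tH^2(V)$, with cokernel killed by $c_0$. By Poitou--Tate duality, the pullback of $\lambda$ is a class $y\in\rH^1(G,V^\vee(1))$.

The pullback of $\lambda$ kills the image of the connecting map $\rH^1_\Sigma(\tilde S)\to\rH^2_\Sigma(V)$. Indeed, $\rH^1_\Sigma(\tilde S)$ is generated by the elements $\phi\otimes a$ with $\phi$ split, and by the images of the groups $\rH^0(G_v,\tilde S)$. The former map to $\pm\bar a\beta(\phi)$ in $\tH^2(V)$, because $x\cup\phi+\phi\cup x$ is the coboundary of $-\phi x$, which vanishes on each $G_v$. The latter map to zero, because $x|_{G_v}$ comes from $\rH^1(U_v)$.

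Hence this pullback extends to $\rH^2_\Sigma(Z)$. Its composite with $\rH^2_c(Z)\to\rH^2_\Sigma(Z)$ kills the image of $\bigoplus_{\fq\in Q}\rH^1(G_\fq,Z)$. By duality we obtain a lift $z\in\rH^1(G,Z^\vee(1))$ of $y$ that is locally trivial on $Q$. It is therefore unramified outside $\Sigma\cup Q^0$, and locally trivial at every silent prime.

\emph{Step 3: commutators.} Let $\CN\subset G_F$ be the subgroup acting trivially on all $W_i\otimes S_m$ and on $H(E[p],\mu_{p^n})$. Let $g,h\in\CN$, and let $\nu$ be their commutator. Then $\nu$ acts trivially on $Z$, and $z(\nu)\in\tilde S^\vee(1)$ since $y$ is a homomorphism on $\CN$.

By Chebotarev, both $\sigma_0$ and $\nu\sigma_0$ are Frobenius elements at silent primes, in any given finite extension. So $z(\nu)=z(\nu\sigma_0)-z(\sigma_0)$ lies in $(\sigma_0-1)Z^\vee(1)$. Now $\sigma_0$ acts on $Z^\vee(1)$ as an involution, and trivially on $\tilde S^\vee(1)$. Therefore $z(\nu)=0$. This means that $z(gh)=z(hg)$, or $(g-1)z(h)=(h-1)z(g)$. Evaluating on $\tilde S$ gives
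\[
\langle a\,x(g),y(h)\rangle=\langle a\,x(h),y(g)\rangle\qquad(a\in S_m,\ g,h\in\CN).
\]

\emph{Step 4: conclusion.} The $S_m$-span of the pairs $(x(g),y(g))$, $g\in\CN$, is a $G_F$-submodule of $V\oplus V^\vee(1)$. By Step 3 it is isotropic for the natural alternating pairing. By the choice of $c_1$, for almost all $n$ it contains $((c_1\theta x_{i,a}(g))_a,0)$ for every $i$ and every $\theta\in\End_S(W_i\otimes S)$. Hence
\[
\sum_a\langle c_1\theta x_{i,a}(g),y_{i,a}(h)\rangle=0\qquad(g,h\in\CN).
\]
Fix $i$, $h$ and $w\in W_i$. After trivializing $\mu_{p^n}$, define $\ell_a\in S_m^\vee$ by $\ell_a(s)=\langle sw,y_{i,a}(h)\rangle$. Taking $\theta=w\otimes w^*$ for all $w^*\in W_i^*$, we see that the cocycle $\sum_ac_1x_{i,a}\otimes\ell_a$, with values in $W_i\otimes S_m^\vee$, vanishes on $\CN$. It is a coboundary, because $\sigma_0$ is central in $G_F/\CN$ and acts by $-1$.

By (N2), the class $\sum_ac_0c_1x_{i,a}\otimes\ell_a$ is then zero in $\tH^1(W_i\otimes S_m^\vee)$, which is a submodule of a power of $S_m^\vee$. By Cramer's rule, $c_0c_1c_2\ell_a=0$. Thus $c_0c_1c_2y$ vanishes on $\CN$, and it is zero by the same use of $\sigma_0$. Hence $c\lambda=0$.
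\end{proof}

\begin{lemma}\label{lem:versal}
Take a split extension as in Proposition~\ref{prop:versal}, and a prime $\fQ$ of $R'$. Let $h_i$ be the corank of $\sD_i'(\fQ)$.
\begin{itemize}
\item[(a)] There is a prime $\fP$ of $R$ with $\fQ\subset\fP+(Y)$ and $\hgt\fP\leq\hgt\fQ$.
\item[(b)] If the extension is versal at $\fQ$, then $\sum_ih_i^2\leq\hgt\fQ$. If moreover $h_i=1$, then some $\partial(\det\sD_i')/\partial Y_l$ is not in $\fQ$.
\item[(c)] If $\fP$ is nondegenerate, then $\det\sD_i'\notin\fP R'$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\dim R'/(\fQ+(Y))\geq\dim R'/\fQ-r$. For (b), choose bases over $R'_\fQ$ in which $\sD_i'$ is the sum of an identity block and an $h_i\times h_i$ block with entries in $\fQ$. Versality says that these $\sum h_i^2$ entries have linearly independent $Y$-gradients modulo $\fQ$. They are therefore independent in the cotangent space of the regular ring $R'_\fQ$, and both assertions follow. For (c), the extension is versal at $\fQ=\fP R'$ by openness. This ideal is stable under each $\partial/\partial Y_l$, so the gradients vanish and all $h_i$ are zero.
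\end{proof}

\subsection{Coprimality and irreducibility}

By Lemma~\ref{lem:GW}, we can extend any family by adding one basis element $f_v$ for each $v\in\Sigma$, where the new characters are unramified on $\Sigma$ and send $\Fr_v$ to $f_v$. Call the resulting family, and its split extensions, \emph{prepared}.

We locate the degenerate primes of a prepared family in two cases: the list of all twists $E^\eta$ over $R_F$, and the single curve $E$ over $R_M$, for $H=M$ as in Hypothesis~\ref{W}. We write $\Fr_w$ also for its image in $\Gamma_L\times\CG$.

Consider (N1). In the first case the $W_i$ are irreducible and distinct, since $\bar\rho|_{G_H}$ is absolutely irreducible. In the second case $W|_{G_M}=T(\Psi)\oplus T(\Psi^c)$, so $W$ is absolutely irreducible unless $\fP$ contains the augmentation ideal $I^-$ of $\Gamma_M^-$, which has height $d$. In both cases, comparing determinants shows that an isomorphism with a Tate dual forces $\Psi^2\equiv1$ or $\Psi\Psi^c\equiv1$ modulo $\fP$. Evaluating at $\Fr_v^2$ gives a monic relation on each $f_v$, so $\hgt\fP\geq\#\Sigma_0\geq3$.

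Next, (N2) holds unless $\fP$ contains one of the following ideals, attached to a prime $w$ of $L$ above some $v\in\Sigma$:
\begin{enumerate}
\item for $w\mid p$, the ideal generated by $\Psi(I_w)-1$ and $e=\alpha_w\Fr_w-1$, which kills $\rH^0(G_w,T_w^-\otimes N)$;
\item for $w\mid p$, the ideal generated by $\Psi(I_w)-1$ and $e=\alpha_w^{-1}\Fr_w-1$, which kills $\rH^2(G_w,T_w^+\otimes N)$;
\item for $w$ multiplicative with the $p$-torsion unramified, the ideal generated by $z=p$ and $e=a_w\Fr_w-1$, a power of which kills the Frobenius invariants of $(T\otimes N)^{I_w}/(T^{I_w}\otimes N)$;
\item for $w$ above a marked prime $\fq$, the ideal generated by $z=\sigma_\fq-1$ and $e=P_{t_\fq}(\Fr_w)$, which kills $\rH^2(G_w,T\otimes N)$.
\end{enumerate}
At the other primes the groups in (N2) vanish; at additive primes this is because $E[p]^{I_w}=0$ for $p>3$. Each proper ideal in the list has height at least $2$.

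Call an $H$-family without marked primes \emph{generic} if the elements $\CD^\Phi(E^\eta/F)$, for $\eta$ a character of $\Gal(H/F)$, are pairwise coprime and prime to $p$. It is then also generic for each subfield of $H$ containing $F$.

\begin{prop}\label{prop:generic}
Generic $H$-families exist.
\end{prop}

\begin{proof}
For a prepared family, every prime of $R_F$ of height at most $1$ is nondegenerate. Take the extension of Proposition~\ref{prop:versal}. By Lemma~\ref{lem:versal}(a) it is versal at every prime of height one, so by (b) such a prime contains at most one of the determinants. By (c), none is divisible by $p$.
\end{proof}

\begin{prop}\label{prop:irred}
Assume Hypothesis~\ref{W}. Every $M$-family has an extension $\Phi$, with the same marked primes, such that $\CD^\Phi(E/M)$ is a unit or is irreducible in $R_M\otimes\cO$ for the ring of integers $\cO$ of every finite extension of $\Q_p$.
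\end{prop}

\begin{proof}
Start from a prepared family. Let $J$ denote the ideal generated by $\CD=\CD^\Phi(E/M)$ and all its partial derivatives. We first make a split extension after which no degenerate prime of height at most $2$ contains $J$.

Let $\fP$ be a prime of height $2$ containing one of the ideals (1)--(4). In cases (1) and (2), the group $\Psi(I_w)$ then has rank one. It surjects onto $\Gamma_M^+$, so its generator $g_w$ is not a $p$-th power; put $z=g_w-1$. In all four cases $v$ splits in $M$, the element $z$ involves none of the $f_{v'}$, and $e$ is a unit times a monic polynomial in $f_v$ involving no other $f_{v'}$.

The prime $\fP$ contains only one of the listed ideals. For ideals at different $v$ this is clear from heights. For (1) and (2) at the same $w$, use $\alpha_w^2\neq1$. For ideals at $w$ and $\bar w$, use that $g_w$ and $g_{\bar w}$ are independent if $w\mid p$, and that $\Fr_w\neq\Fr_{\bar w}$ in $\Gamma_M$ otherwise. For marked primes this last fact is part of the definition; the others follow from $\Gamma_M^-\otimes\Q\simeq(M\otimes\Q_p)^-$. Also $\partial e/\partial f_v\notin\fP$, since $e$ is linear in $f_v$ or has discriminant a unit times $t_\fq^2-4\neq0$.

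Over $R_M/(z)$ we change the local condition at $w$ as follows.
\begin{enumerate}
\item Enlarge $U_w$ to the cochains whose image in $T_w^-\otimes R_M/(z)$ is inflated from $G_w/I_w$.
\item Here $U_w$ is represented by free modules in degrees $1$ and $2$, and its $\rH^2$ is the quotient of the coefficient ring by $e$. So it is the sum of a free module in degree $1$ and the two-term complex given by $e$. Discard the latter summand.
\item Use the unramified condition for the whole of $E[p]$.
\item Use the unramified condition in place of the relaxed one.
\end{enumerate}
In each case the offending group in (N2) becomes zero, so $\fP/(z)$ is nondegenerate for the new complex. The two complexes differ by a two-term complex with determinant $e$. Thus the new determinant $\CD^\flat$ satisfies $\CD\sim e\,\CD^\flat$ modulo $z$, and this persists in split extensions. By Lemma~\ref{lem:versal}(c), after a split extension with ring $R'$ we have $\CD^\flat\notin\fP R'$. Then $\partial\CD/\partial f_v\notin\fP R'$.

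The only other degenerate prime of height at most $2$ is $I^-$, when $d=2$. Modulo $I^-$, the element $\CD$ is a product of two determinants over $R_F$. By Lemma~\ref{lem:versal}(c) for the zero ideal, these are nonzero after a split extension. Only finitely many primes have been considered, so one split extension $\Phi'$ serves for all. Each degenerate prime of height at most $2$ for $\Phi'$ is extended from one of them, and so does not contain $J$.

Now apply Proposition~\ref{prop:versal} to $\Phi'$, obtaining $\Phi$. Suppose that $\CD=C_1C_2$ with non-units $C_i\in R_M\otimes\cO$. Then $J\subset(C_1,C_2)$, so $J$ lies in a prime $\fQ$ of $R_M$ of height at most $2$. The prime $\fP$ given by Lemma~\ref{lem:versal}(a) contains the ideal $J$ of $\Phi'$, so it is nondegenerate. Hence $\Phi$ is versal at $\fQ$. By Lemma~\ref{lem:versal}(b) the corank at $\fQ$ is $1$ and $J\not\subset\fQ$, a contradiction.
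\end{proof}

\section{The opposite divisibility}\label{sec:opp}

In this section $M/F$ satisfies Hypothesis~\ref{W}, all families are $M$-families, and we omit $E/M$ from the notation.

\subsection{Wan's divisibility in a family}

Our goal is the following.

\begin{thm}\label{thm:opp}
Let $\Phi_*$ be a family without marked primes. For some $\epsilon=\pm1$, the element $(\CD^{\Phi_*})^{[\epsilon]}$ divides $\CL^{\Phi_*}/\Omega$ in $R_M$.
\end{thm}

For a finite order character $\chi$ of $\CG$, write $x(\chi)\in\Lambda_M\otimes\overline\Q_p$ for the specialization of $x$ at $\chi$.

\begin{lemma}\label{lem:norm}
Let $\Phi$ be any family. If $\CL^\Phi(\chi)\neq0$, then it divides $\prod_{j=1}^{{\rm order}(\chi)}\CD^\Phi(\chi^j)$ in $\Lambda_M\otimes\overline\Q_p$.
\end{lemma}

\begin{proof}
Let $F'$ be the fixed field of $\chi\circ\phi_n$. It is a totally real cyclic $p$-extension of $F$, ramified only at auxiliary primes. The residue characteristics of these primes split in the imaginary quadratic field of (W1). Each prime of $F$ has an odd number of primes above it in $F'$, all of $p$-power local degree. It follows that $E/F'$ satisfies our standing assumptions and that $MF'/F'$ satisfies Hypothesis~\ref{W}.

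Apply Theorem~\ref{thm:wan} over $MF'$, project to $\Lambda_M$, and tensor with $\overline\Q_p$. By \eqref{eq:interp} and Shapiro's lemma, both sides factor over the characters of $\Gal(F'/F)$. The tame Gauss sums that occur are constants times group elements. Retaining only the factor for $\chi$ on the analytic side, we get
\[
P_n^{\rm alg}\,\CL_n(\chi)\ \Big|\ P_n^{\rm an}\prod_j\CD_n(\chi^j)\qquad\text{in }\Lambda_M\otimes\overline\Q_p.
\]
Here $\CL_n$ and $\CD_n$ are the elements at level $n$. The factors $P_n^{\rm alg}$ and $P_n^{\rm an}$ are the products of the two kinds of Euler factors in the proof of Lemma~\ref{lem:formal}, over the marked primes with $\chi(\sigma_\fq)=1$. Their limits are nonzero and agree up to a unit.

After division by $\Omega$, the left side has a nonzero limit in $\Lambda_M\otimes\Z_p[\chi]$. Its $\mu$-invariant is thus bounded for almost all $n$, and so are the denominators of the quotients. Passing to the limit and cancelling the Euler factors proves the lemma.
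\end{proof}

\subsection{Choice of a family}

For a family $\Phi$, let $p^{m(\Phi)}$ be the largest power of $p$ dividing $\CL^\Phi/\Omega$. By Proposition~\ref{prop:nonzero} and Lemma~\ref{lem:formal}, $m(\Phi)$ is finite and does not increase under extension. Choose an extension $\Phi_0$ of $\Phi_*$, with group $\CG_0$, for which $m=m(\Phi_0)$ is minimal. All extensions of $\Phi_0$ then have the same $m$.

The prime $\fP_0=(p,\CG_0-1)$ is nondegenerate, since the Frobenius elements in (3) and (4) are nontrivial in $\Gamma_M$. By Lemma~\ref{lem:mark} and Proposition~\ref{prop:versal}, we may assume that $\Phi_0$ has a marked prime $\fq'$ and is versal at $\fP_0$.

\begin{lemma}\label{lem:line}
There is $\pi:\CG_0\to u^{\Z_p}$, sending $\sigma_{\fq'}$ to a generator, such that the images $A_0,B_0\in\Lambda_M\ps{u-1}$ of $\CL^{\Phi_0}/p^m\Omega$ and $\CD^{\Phi_0}$ are nonzero modulo $p$, and $B_0(\zeta)\neq0$ for every $\zeta\in\mu_{p^\infty}$.
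\end{lemma}

\begin{proof}
Let $1+Y_i$ run over a basis of $\CG_0$, and let $\pi_b(1+Y_i)=u^{b_i}$. Let $k$ be the residue field of $\fP_0$. Locally at $\fP_0$, the element $\CD^{\Phi_0}$ is a unit times the determinant of an $h\times h$ matrix congruent to $pC_0+\sum_iY_iC_i$ modulo $\fP_0^2$, where the $C_i$ with $i\geq1$ span $M_h(k)$.

Let $\ell(b)$ be the exponent of $\pi_b(\sigma_{\fq'})$ modulo $p$, a nonzero linear form. In suitable $k$-linear coordinates, the nonzero form $\ell(b)\det(\sum_ib_iC_i)$ has degree at most $2$ in each variable. It is therefore not in the ideal $(b_1^p,b_2^p,\dots)$, which does not depend on the coordinates. By \cite[Thm.~1.2]{Alon}, it is nonzero at some $\Fp$-point $\bar b$.

Let $b$ lift $\bar b$. For $\zeta\neq1$ we have $p\in(\zeta-1)^2$, so $B_0(\zeta)$ is $(\zeta-1)^h$ times a unit of $(\Lambda_M)_{(p)}[\zeta]$. In the same way $B_0\not\equiv0\pmod p$. Also $B_0(1)\neq0$ by Proposition~\ref{prop:nonzero}.

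It remains to choose the lift so that $A_0\not\equiv0\pmod p$. If $\CG_0$ has rank at least $2$, there are infinitely many prime ideals $(g-1)$ with $g\notin\CG_0^p$ killed by $\bar b$. One of them does not contain the reduction of $\CL^{\Phi_0}/p^m\Omega$. Pass to $\CG_0/g^{\Z_p}$ and repeat.
\end{proof}

Modulo $p$, write $A_0=(u-1)^aA_0'$ and $B_0=(u-1)^hB_0'$, where $A_0'(1)$ and $B_0'(1)$ are nonzero in $\Fp\ps{\Gamma_M}$. Since $d\geq2$, there is $\gamma\in\Gamma_M^-$, not a $p$-th power, such that $\gamma-1$ divides neither of these. Use Lemma~\ref{lem:mark} to add a marked prime $\fq$ with $\gamma_\fq=\gamma$ and $\pi(g_\fq)=u$. Then apply Proposition~\ref{prop:irred}. Let $\Phi$ be the resulting family, with group $\CG$, and put
\[
A=\CL^\Phi/p^m\Omega,\qquad B=\CD^\Phi,\qquad P=P_{t_\fq}.
\]
Identify $u$ with $g_\fq$. Then $\CG=u^{\Z_p}\times\CH$, where $\CH$ is the kernel of $\CG\to\CG_0\to u^{\Z_p}$ and contains $\sigma_\fq$. By Lemma~\ref{lem:formal}, modulo $(p,\CH-1)$ we have
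\begin{equation}\label{eq:shape}
A\sim(u-1)^a(\gamma-u)^2(\gamma-u^{-1})^2A_0',\qquad B\sim(u-1)^h(\gamma-u)^2(\gamma-u^{-1})^2B_0'.
\end{equation}
In particular $B$ is not a unit, so it is irreducible over every $\cO$.

\subsection{Proof of Theorem~\ref{thm:opp}}

Write $\Gamma_M=\gamma^{\Z_p}\times\Gamma'$, and let $\CE$ be the completion of the discrete valuation ring $\Z_p\ps{\Gamma'}_{(p)}$. The completion of $R_M$ at the prime $(p,\gamma-1,\CG-1)$ is $\CE\ps{\gamma-1}\ps{\CG}$, and $A_0'$ and $B_0'$ are units at this prime. We write $A(\gamma,u,\chi)$ and $B(\gamma,u,\chi)$, with $\chi$ a finite order character of $\CH$. Zeros in $\gamma$ are taken in the open unit disc about $1$ over an algebraic closure of ${\rm Frac}(\CE)$, with valuation $\val$.

\emph{Step 1: matching zeros.} Fix $\chi$, and let $\nu$ be the valuation of a uniformizer of $\Z_p[\chi]$. Call $\zeta\in\mu_{p^\infty}$ \emph{large} if $\zeta\neq1$ and $\max(a,h)\val(\zeta-1)\leq\nu/2$. Let $\zeta$ be large and $j\in\Z$. By \eqref{eq:shape}, each of $A(\gamma,\zeta,\chi)$ and $B(\gamma,\zeta,\chi^j)$ is, up to a constant and a unit, congruent to $(\gamma-\zeta)^2(\gamma-\zeta^{-1})^2$ modulo valuation $\geq\nu/2$. So each has zeros, and every zero $x$ satisfies
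\begin{equation}\label{eq:near}
\val(x-\zeta)\geq\nu/8\quad\text{or}\quad\val(x-\zeta^{-1})\geq\nu/8.
\end{equation}

Let the order of $\zeta$ tend to infinity, and choose a zero $x_\zeta$ of $A(\gamma,\zeta,\chi)$. Eventually $\val(x_\zeta-1)=\val(\zeta-1)$, which tends to $0$. By Lemma~\ref{lem:norm}, $B(x_\zeta,\zeta^j,\chi^j)=0$ for some $j=j(\zeta)$.

Eventually $\zeta^j$ must be large. Otherwise it lies in a fixed finite set, which forces $\chi^j=1$. But the finitely many series $B(\gamma,\zeta^j,1)$ that then occur are nonzero by Lemma~\ref{lem:line}, so they have only finitely many zeros.

Applying \eqref{eq:near} to both $\zeta$ and $\zeta^j$ gives $\zeta^j=\zeta_0\zeta^\epsilon$, with $\epsilon=\pm1$ and $\val(\zeta_0-1)\geq\nu/8$. Thus $\zeta_0$ lies in a finite set, and eventually $j\equiv\epsilon$ modulo the order of $\chi$. We conclude that for each $\chi$ there are $\epsilon$ and $\zeta_0$ such that
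\begin{equation}\label{eq:common}
A(x,\zeta,\chi)=B(x,\zeta_0\zeta^\epsilon,\chi^\epsilon)=0
\end{equation}
has solutions $(x,\zeta)$ with infinitely many different $x$.

\emph{Step 2: a common factor.} Let $w$ be a new multiplicative variable. By \eqref{eq:shape} and Weierstrass preparation in $u-1$, the quotient of $\CE\ps{\gamma-1,w-1}\ps{\CG}$ by $A$ is finite free over $\CE\ps{\gamma-1,w-1}\ps{\CH}$. Let ${\rm Res}_\epsilon$ be the determinant of multiplication on this quotient by the image of $B$ under
\[
u\mapsto wu^\epsilon,\qquad g\mapsto g^\epsilon\quad(g\in\CH).
\]
By \eqref{eq:common}, for each $\chi$ there are $\epsilon$ and $\zeta_0$ such that ${\rm Res}_\epsilon(\gamma,\zeta_0,\chi)$ vanishes identically in $\gamma$.

Expand in powers of $\gamma-1$, and apply the $\Z_p$-linear forms $\CE\to\Z_p$, which separate points. We see that the set of $(\zeta_0,\chi)\in\mu_{p^\infty}\times\widehat\CH$ where ${\rm Res}_\epsilon$ vanishes identically is the set of torsion zeros of an ideal of $\Z_p\ps{w-1}\ps{\CH}$. By Monsky's theorem \cite[\S2]{Mon}, the set of torsion zeros of such an ideal is a finite union of cosets of divisible subgroups.

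The projections of these cosets, for the two signs, cover $\widehat\CH$. A divisible group is not a finite union of cosets of proper subgroups, so one coset projects onto $\widehat\CH$. Hence there are $\epsilon$, $\zeta_0$, $g_0\in\CH$ and $k\geq0$ such that ${\rm Res}_\epsilon$ vanishes at $(\zeta_0\chi(g_0),\chi^{p^k})$ for all $\chi$.

Let $\cO$ contain $\zeta_0$, $\mu_{p^k}$ and the roots $\beta^{\pm1}$ of $P$. Put $\kappa=\zeta_0g_0$, and define $\Lambda_M\otimes\cO$-algebra endomorphisms of $R_M\otimes\cO$ by
\[
\theta_0:\ u\mapsto u,\ g\mapsto g^{p^k};\qquad\theta_1:\ u\mapsto\kappa u^\epsilon,\ g\mapsto g^\epsilon\qquad(g\in\CH).
\]
A power series vanishing at all torsion points is zero. So $\theta_1\theta_0B$ is a zero divisor modulo $\theta_0A$ in the completed ring, and by flatness also in $R_M\otimes\cO$. These two elements therefore have a common factor.

\emph{Step 3: $\theta_0B$ is irreducible.} The map $\theta_0$ is a finite flat covering, \'etale away from $p$. Its Galois group is a $p$-group acting trivially modulo a uniformizer of $\cO$. Since $B$ is irreducible and prime to $p$, the element $\theta_0B$ is a product of $p^i$ conjugate primes for some $i$, all with the same reduction. But $\gamma-u$ has multiplicity exactly $2$ in \eqref{eq:shape}, so $i=0$. As $\theta_1$ is an automorphism, we obtain
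\begin{equation}\label{eq:div}
\theta_1\theta_0B\mid\theta_0A.
\end{equation}

\emph{Step 4: removing $\kappa$.} Work modulo $\sigma_\fq-1$. There both $A$ and $B$ are divisible by $P(\gamma u)P(\gamma^{-1}u)$. Since $P(x^{-1})=x^{-2}P(x)$, the divisibility \eqref{eq:div} shows that $P(\kappa^\epsilon\gamma u)$ divides $\theta_0A$.

Modulo $\CH-1$ and the uniformizer, the two prime factors of $P(\kappa^\epsilon\gamma u)$ reduce to $\gamma u-1$. By \eqref{eq:shape}, this does not divide the reduction of $\theta_0A/P(\gamma u)$. Hence $P(\kappa^\epsilon\gamma u)\sim P(\gamma u)$, that is,
\[
\{\kappa^{-\epsilon}\beta,\kappa^{-\epsilon}\beta^{-1}\}=\{\beta,\beta^{-1}\}.
\]
Thus $\kappa^2=1$, and so $\kappa=1$ modulo $\sigma_\fq-1$.

Now \eqref{eq:div} reads $\theta_0(B^{[\epsilon]})\mid\theta_0A$ modulo $\sigma_\fq-1$. By faithful flatness, $B^{[\epsilon]}$ divides $A$ in $R_M/(\sigma_\fq-1)$. Project to the group of $\Phi_*$, and cancel the factors at the marked primes given by Lemma~\ref{lem:formal}(a). This proves the theorem.\qed

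\section{Base change}\label{sec:bc}

\subsection{The equality under Hypothesis~\ref{W}}

Let $\mathcal S_L\subset R_L$ be the set of elements whose augmentation is a unit of $\Lambda_L[1/p]$.

\begin{prop}\label{prop:equal}
Assume Hypothesis~\ref{W}, let $\eta$ be the character of $M/F$, and let $\Phi$ be an $M$-family without marked primes. There is $\epsilon=\pm1$ such that:
\begin{itemize}
\item[(a)] $\CL^\Phi(E/M)$ is the product of $\CD^\Phi(E/M)^{[\epsilon]}$, a nonzero constant and an element of $\mathcal S_M$;
\item[(b)] if $p\nmid\CD^\Phi(E/F)\,\CD^\Phi(E^\eta/F)$, then in $R_F$
\[
\frac{\CL^\Phi(E/F)}{\Omega_E^+}\cdot\frac{\CL^\Phi(E^\eta/F)}{\Omega_E^-}\sim\bigl(\CD^\Phi(E/F)\,\CD^\Phi(E^\eta/F)\bigr)^{[\epsilon]}.
\]
\end{itemize}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:opp}, we have $\CL^\Phi(E/M)/\Omega_E^+\Omega_E^-=c\cdot\CD^\Phi(E/M)^{[\epsilon]}$, where $c$ is a constant multiple of an element of $R_M$. By Theorem~\ref{thm:wan} and Lemma~\ref{lem:period}, $\CD(E/M)$ is an integral multiple of $\Theta(E/M)/\Omega_E^+\Omega_E^-$. It is nonzero, so the augmentation of $c$ has an integral inverse. This gives (a).

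Let $c^+$ be the image of $c$ under $R_M\to R_F$. By Lemma~\ref{lem:formal}(c), it is the ratio of the two sides in (b), up to a unit. The left side is integral by \eqref{eq:minus}, and the right side is prime to $p$. So $c^+$ is integral. Its augmentation has an integral inverse, so $c^+$ is a unit.
\end{proof}

\subsection{Separating the twists}

Let $L$ be either $F$, or $FK$ with $K$ satisfying \eqref{disc}. In both cases $L$ is admissible.

\begin{lemma}\label{lem:fields}
Let $H\supset L$ be admissible, and consider finitely many twists of $E$ by characters of $\Gal(H/F)$, with conductors prime to $D_L$. There is a biquadratic extension $B/F$, unramified at the primes dividing $pD_L$ and linearly disjoint from $H(E[p])$, with the following property. The field $LB$ is CM, and over its maximal real subfield each of the twists satisfies our standing assumptions and Hypothesis~\ref{W} for $LB$.
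\end{lemma}

\begin{proof}
Let $N$ be the product of the norms of the conductors. Choose a totally real quadratic extension $F_1/F$ that is unramified above $pND_L$, is inert at all bad primes of the twists, and ramifies at a prime unramified in $H(E[p])$. If inertia at a bad prime preserves a line in the residual representation, then so does the decomposition group over $F_1$. So there are no vexing primes over any extension of $F_1$ unramified above $N$.

If $L=F$, take $B=F_1K'$, where $K'$ is an imaginary quadratic field in which all primes dividing $pND_{F_1}$ split, and which ramifies at a prime unramified in $F_1H(E[p])$.

If $L=FK$, take $B=F_1(\sqrt b)$, where $b\equiv1\pmod{4D_K}$ is a large prime such that all primes dividing $pND_{F_1}$ split in $\Q(\sqrt{bD_K})$. These conditions are compatible because $pND_{F_1}$ is prime to $D_K$. Then $b$ splits in $K$, and $LB=BK=B(\sqrt{bD_K})$ is ramified over $B$ exactly at the finite primes dividing $D_K$.

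In both cases the real subfield has even degree, and all its primes dividing $pN$ or its discriminant split in $LB$.
\end{proof}

Put $\mathcal R=R_F[1/p]$ if $L=F$, and $\mathcal R=\mathcal S_L^{-1}R_L$ if $L=FK$. This is a factorial ring, stable under $[-1]$. Write $a\approx b$ if $a$ and $b$ differ by a nonzero constant and a unit of $\mathcal R$.

\begin{prop}\label{prop:sep}
Every admissible field containing $L$ lies in an admissible field $H$ such that, for every generic $H$-family $\Phi$, we have
\[
\CL^\Phi(E/L)\approx\CD^\Phi(E/L)^{[\epsilon]}\qquad\text{for some }\epsilon=\pm1.
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:fields} to $E$, obtaining $B_0$ with character group $\Delta_0$. Apply it three more times to the four curves $E^\xi$, $\xi\in\Delta_0$, each time adjoining the previous fields. This gives $B_1,B_2,B_3$, with character groups $\Delta_j$ that pairwise intersect trivially. Let $H$ be the compositum of all these fields with the given one.

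Let $\Phi$ be generic, and write $\CL_\eta$ and $\CD_\eta$ for the elements attached to $E^\eta/L$. The $\CD_\eta$, for $\eta\in\prod_j\Delta_j$, are nonzero and pairwise coprime. For $L=F$ this is the definition. For $L=FK$, a common non-unit factor would map to a common non-unit factor of their images in $R_F$, which is excluded by Lemma~\ref{lem:formal}(c).

The restriction of $\Phi$ to the real subfield of $LB_j$ is an $LB_j$-family. Apply Proposition~\ref{prop:equal} to it, using part (b) if $L=F$ and part (a) if $L=FK$. By Lemma~\ref{lem:formal}(c), we get
\begin{equation}\label{eq:product}
\prod_{\eta\in\Delta_j}\CL_{\xi\eta}\approx\prod_{\eta\in\Delta_j}\CD_{\xi\eta}^{[\epsilon(j,\xi)]}
\end{equation}
for $j=1,2,3$ and $\xi\in\Delta_0$, and also for $j=0$ and $\xi=1$.

Fix $\xi$. Two of the three signs $\epsilon(j,\xi)$ with $j\geq1$ agree; call their value $\epsilon_\xi$. The greatest common divisor of the two corresponding right sides is $\CD_\xi^{[\epsilon_\xi]}$. Hence $\CL_\xi$ divides $\CD_\xi^{[\epsilon_\xi]}$ in $\mathcal R$, up to a constant. By \eqref{eq:product} for $j=0$, the products $\prod_\xi\CL_\xi$ and $\prod_\xi\CD_\xi$ have the same number of prime factors in $\mathcal R$. This number is unchanged by applying $[-1]$ to any of the factors. So $\CL_\xi\approx\CD_\xi^{[\epsilon_\xi]}$ for every $\xi$.
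\end{proof}

The conclusion persists when $H$ is enlarged. So the proposition can be applied to several pairs $(E,L)$ with a single family, which exists by Proposition~\ref{prop:generic}.

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{thm:cyc}]
Proposition~\ref{prop:sep} with $L=F$ gives a generic family $\Phi$ with
\begin{equation}\label{eq:final}
\CL^\Phi(E/F)/\Omega_E^+\sim p^e\,\CD^\Phi(E/F)^{[\epsilon]}
\end{equation}
for some $e\in\Z$. The left side lies in $R_F$ and $p\nmid\CD^\Phi(E/F)$, so $e\geq0$. Taking augmentations and using \eqref{eq:ch} proves (a).

For (b), choose an imaginary quadratic field $K'$ in which all primes dividing $pD_F\Nm\fn$ split, except that when $d$ is odd the prime $\ell$ in \eqref{mult} is inert. Then $FK'/F$ satisfies Hypothesis~\ref{W}. We may require $K'$ to ramify at any large prime, so it can be adjoined to any given admissible field, and we take $H\supset FK'$. By Proposition~\ref{prop:equal}(b), the product of the integral elements $\CL^\Phi(E/F)/\Omega_E^+$ and $\CL^\Phi(E^{K'}/F)/\Omega_E^-$ is prime to $p$. Hence $e=0$ in \eqref{eq:final}.
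\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CM}]
Proposition~\ref{prop:sep} with $L=M$ gives $s_1,s_2\in\mathcal S_M$ and a nonzero constant $C$ such that
\begin{equation}\label{eq:finalCM}
s_1\cdot\CL^\Phi(E/M)/\Omega_E^+\Omega_{E^K}^+=C\,s_2\cdot\CD^\Phi(E/M)^{[\epsilon]}.
\end{equation}
Taking augmentations gives $\CL_p(E/M)\sim C'\,\CD(E/M)$, where the nonzero constant $C'$ is defined by $C\,s_2(1)\sim C's_1(1)$. This proves (a).

Under the hypotheses of (b), the curve $E^K$ also satisfies the hypotheses of Theorem~\ref{thm:cyc}(b), by \eqref{disc}. So we can choose $H$ and $\Phi$ such that, in addition, \eqref{eq:final} holds with $e=0$ for both $E$ and $E^K$. Projecting \eqref{eq:finalCM} to $R_F$ gives
\[
s_1^+\cdot\CD^\Phi(E/F)^{[\epsilon_1]}\,\CD^\Phi(E^K/F)^{[\epsilon_2]}\sim C\,s_2^+\cdot\bigl(\CD^\Phi(E/F)\,\CD^\Phi(E^K/F)\bigr)^{[\epsilon]}
\]
for some signs $\epsilon_1,\epsilon_2$, where $s_i^+$ is the image of $s_i$. Compare the terms of lowest total degree in the variables of $\CG$. The two determinants are nonzero, and $[-1]$ changes their lowest terms only by a sign. Hence $s_1^+(1)\sim C\,s_2^+(1)$, and $C'$ is a $p$-adic unit.
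\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2var}]
Let $\Omega_E$ and $\Omega_{E^K}$ be the real N\'eron periods. By Theorem~\ref{thm:CM}(a), we have $\Theta(E/K)/\Omega_E\Omega_{E^K}\sim C\,\CD(E/K)$ for a nonzero constant $C$. On the cyclotomic line, the left side becomes the product of the Mazur--Swinnerton-Dyer $p$-adic $L$-functions of $E$ and $E^K$, which is nonzero by \cite{Roh}. The right side becomes $C\,\CD(E/\Q)\,\CD(E^K/\Q)$.

Mazur's Main Conjecture holds integrally for $E$ and $E^K$. This is \cite[Thm.~1.1.2]{BCS} when some $\sigma\in G_{\Q(\mu_{p^\infty})}$ has $T/(\sigma-1)T\simeq\Z_p$, and \cite{FW}, \cite[Thm.~C]{Xu} in general. Hence $C$ is a $p$-adic unit.
\end{proof}

\begin{thebibliography}{Nek12}

\bibitem[Alo99]{Alon} N.~Alon, \emph{Combinatorial Nullstellensatz}, Combin. Probab. Comput. \textbf{8} (1999), 7--29.

\bibitem[BW19]{BW} D.~Barrera Salazar and C.~Williams, \emph{$P$-adic $L$-functions for ${\rm GL}_2$}, Canad. J. Math. \textbf{71} (2019), 1019--1059.

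\bibitem[BCS24]{BCS} A.~Burungale, F.~Castella and C.~Skinner, \emph{Base change and Iwasawa Main Conjectures for ${\rm GL}_2$}, arXiv:2405.00270.

\bibitem[CGS23]{CGS} F.~Castella, G.~Grossi and C.~Skinner, \emph{Mazur's main conjecture at Eisenstein primes}, arXiv:2303.04373.

\bibitem[CG96]{CG} J.~Coates and R.~Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. \textbf{124} (1996), 129--174.

\bibitem[CV07]{CV} C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in: $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. \textbf{320} (2007), 121--186.

\bibitem[FW26]{FW} Y.~Fan and X.~Wan, preprint, 2026; described in \cite[\S1.7]{Xu}.

\bibitem[Gee11]{Gee} T.~Gee, \emph{Automorphic lifts of prescribed types}, Math. Ann. \textbf{350} (2011), 107--144.

\bibitem[Gre99]{Gr} R.~Greenberg, \emph{Iwasawa theory for elliptic curves}, in: Lecture Notes in Math. \textbf{1716} (1999), 51--144.

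\bibitem[Har87]{Har} S.~Haran, \emph{$p$-adic $L$-functions for modular forms}, Compositio Math. \textbf{62} (1987), 31--46.

\bibitem[Hid94]{Hida} H.~Hida, \emph{On the critical values of $L$-functions of ${\rm GL}(2)$ and ${\rm GL}(2)\times{\rm GL}(2)$}, Duke Math. J. \textbf{74} (1994), 431--529.

\bibitem[Kat04]{Kato} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[KY24]{KY} T.~Keller and M.~Yin, \emph{On the anticyclotomic Iwasawa theory of newforms at Eisenstein primes of semistable reduction}, arXiv:2402.12781.

\bibitem[KN23]{KN} D.~Kriz and A.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.

\bibitem[Kur14]{Kur} M.~Kurihara, \emph{Refined Iwasawa theory for $p$-adic representations and the structure of Selmer groups}, M\"unster J. Math. \textbf{7} (2014), 149--223.

\bibitem[LZ20]{LZ} D.~Loeffler and S.~L.~Zerbes, \emph{Iwasawa theory for quadratic Hilbert modular forms}, arXiv:2006.14491.

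\bibitem[Maz72]{Maz} B.~Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. \textbf{18} (1972), 183--266.

\bibitem[MT87]{MT} B.~Mazur and J.~Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. \textbf{54} (1987), 711--750.

\bibitem[Mon81]{Mon} P.~Monsky, \emph{On $p$-adic power series}, Math. Ann. \textbf{255} (1981), 217--227.

\bibitem[Nek06]{Nek1} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[Nek12]{Nek2} J.~Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. \textbf{64} (2012), 588--668.

\bibitem[NT16]{NT} J.~Newton and J.~Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma \textbf{4} (2016), e21.

\bibitem[Roh84]{Roh} D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

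\bibitem[Sch18]{Sch} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 811--863.

\bibitem[SU14]{SU} C.~Skinner and E.~Urban, \emph{The Iwasawa Main Conjectures for ${\rm GL}_2$}, Invent. Math. \textbf{195} (2014), 1--277.

\bibitem[Swe20]{Sw} N.~Sweeting, \emph{Kolyvagin's Conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[TW95]{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995), 553--572.

\bibitem[VO14]{VO} J.~Van Order, \emph{Rankin--Selberg $L$-functions in cyclotomic towers, III}, arXiv:1410.4915.

\bibitem[Wan15]{Wan} X.~Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma \textbf{3} (2015), e18.

\bibitem[Xu26]{Xu} R.~Xu, \emph{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.

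\bibitem[YZ24]{YZ} X.~Yan and X.~Zhu, \emph{Main conjectures for non-CM elliptic curves at good ordinary primes}, arXiv:2412.20078.

\end{thebibliography}
\end{document}
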